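# Path-connectedness of spaces of commuting diffeomorphisms of the interval and the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of $C^r$ actions of $\mathbb Z^d$ on the interval is path-connected for every $r\in\{2,3,\dots,\infty\}$. We prove the same for the circle when $r=2$ or $r=\infty$.

## 1. Introduction

Let $V$ be $[0,1]$ or $\mathbb T=\mathbb R/\mathbb Z$. Let $\mathcal R^r_d(V)$ be the space of commuting $d$-tuples $(f_1,\dots,f_d)$ of orientation-preserving $C^r$ diffeomorphisms of $V$, with the $C^r$ topology.

**Previous results.**

- Navas [Na14] proved that $\mathcal R^1_d(V)$ is path-connected.
- Bonatti and Eynard-Bontemps [BE] proved that $\mathcal R^\infty_d([0,1])$ is connected.
- Eynard-Bontemps and Navas [EN21] proved that $\mathcal R^2_d([0,1])$ is connected, and that any two $C^2$ actions on $V$ are joined by a path of $C^{1+\mathrm{ac}}$ actions.
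- In [EN23] they proved path-connectedness in class $C^{1+\mathrm{ac}}$ on both manifolds, and in the real-analytic class on the interval.

In classes $C^2$ and $C^\infty$, the paper [EN23] lists as open both path-connectedness on the interval and connectedness on the circle. The smooth interval problem is the obstacle met in [Ey] when deforming foliations of 3-manifolds. For the smooth circle problem there are partial results [Be, BE, FK, Yo95]. Avila and Krikorian have also announced that smooth minimal actions have sequences of conjugates tending to rotations; this work is unpublished (see [EN23, EN26]).

**Theorem 1.** *For every $d\ge1$, the space $\mathcal R^r_d(V)$ is path-connected if*

- *(a) $V=[0,1]$ and $r\in\{2,3,\dots,\infty\}$, or*
- *(b) $V=\mathbb T$ and $r\in\{2,\infty\}$.*

The case $r=2$ contains both main theorems of [EN21]. Theorem 1 follows from three more precise statements.

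**Theorem 2.** *Let $2\le r\le\infty$, and let $(f_i)\in\mathcal R^r_d(V)$ have a nonempty common fixed set $K$. There are homeomorphisms $h_s$, $s\in[0,1]$, fixing $K$, with $h_0=\mathrm{id}$, such that $(h_sf_ih_s^{-1})_i$ is a continuous path in $\mathcal R^r_d(V)$. The $r$-jets on $K$ are constant along this path. It ends at the time-one maps of commuting $C^r$ vector fields vanishing on $K$.*

**Theorem 3.** *Let $d\ge2$, and let $\rho\in\mathcal R^\infty_d(\mathbb T)$ have rotation numbers $\alpha_i$ with $1,\alpha_1,\dots,\alpha_d$ rationally independent. There are a continuous path $(\rho_s)_{s\in[0,1]}$ in $\mathcal R^\infty_d(\mathbb T)$ with $\rho_1=\rho$, and times $s_n\to1$, such that each $\rho_{s_n}$ is smoothly conjugate to the action by the rotations of angles $\alpha_i$.*

**Theorem 4.** *Suppose $(f_i)\in\mathcal R^2_d(\mathbb T)$ has at least one irrational rotation number. There is a continuous path $(h_s)_{s\ge0}$ of $C^2$ diffeomorphisms such that each $h_sf_ih_s^{-1}$ converges in $C^2$ to a rotation as $s\to\infty$.*

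Theorem 4 answers Questions 1 and 2 of [EN23]. The second is stated there to be open even for one diffeomorphism. We do not settle the general circle case for $3\le r<\infty$, nor Rosenberg's question on *local* path-connectedness.

**Notation.** Circle maps are lifted to maps of $\mathbb R$ commuting with $T(x)=x+1$. The flow of $Y$ is $\phi_Y^t$, and $\|\cdot\|_k$ is the $C^k$ norm. Constants $C,c>0$ may change from line to line, and $A\asymp B$ means $A/C\le B\le CA$.

## 2. Approximate logarithms

**Lemma 2.1.** *Let $I$ be an interval of length at most $C\delta$ containing points $x_0,\dots,x_k$ at mutual distances at least $\delta/C$. For $\psi\in C^k(I)$ and $0\le j\le k$,*
$$\delta^j\sup_I|D^j\psi|\le C'\Big(\max_l|\psi(x_l)|+\delta^k\operatorname{osc}_ID^k\psi\Big),$$
*where $C'$ depends only on $C$ and $k$.*

*Proof.* Subtract the Lagrange polynomial of degree $k$. By Rolle's theorem, each derivative of order at most $k$ of the remainder vanishes somewhere in $I$. Integrate, starting from order $k$. ∎

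In our applications, $\delta$ is comparable to the displacement of a map $f$ with $Df\asymp1$, and $\psi$ is small at some point of every interval $[x,f^2x]$. Suitable points $x_l$ then exist near any given point.

The next lemma is a global version of the formal logarithm of a germ. It loses no derivative.

**Lemma 2.2.** *Let $f=\mathrm{id}+\Delta$ be a $C^r$ diffeomorphism of $[0,1]$, or a lift of a $C^r$ circle diffeomorphism, with $2\le r\le\infty$. There is a positive function $a\in C^{r-1}$ such that $Y=\Delta/a$ is $C^r$ and the error*
$$E_f(x)=\int_x^{f(x)}\frac{dy}{Y(y)}-1\qquad(\Delta(x)\ne0)$$
*satisfies the following.*

- *If $r<\infty$, then $E_f$ is bounded and $E_f=o(|\Delta|^{r-1})$ as $\Delta\to0$.*
- *If $r=\infty$, then $E_f\in\Delta^nC^\infty$ for every $n$. The bounds on $1/a$ and on the $C^k$ norms of $a$ and $E_f/\Delta^n$ are uniform over any family in which $1/Df$ and each $\|\Delta\|_k$ are bounded, whatever the length of the circle.*

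*Proof.* For $s\in[0,1]$ put $f_s=\mathrm{id}+s\Delta$ and
$$w_s(x)=1-s+s\int_0^1Df(x+sv\Delta(x))\,dv .$$
Then $w_s\asymp1$ and $\Delta\circ f_s=w_s\Delta$. The operator $Ab=\int_0^1(b\circ f_s)\,w_s^{-1}\,ds$ satisfies $Ab(x)=\int_x^{f(x)}b/\Delta$ where $\Delta(x)\neq0$. Hence $E_f=Aa-1$.

Set $\kappa_j=\int_0^1w_s^{j-1}ds$, and define
$$e_0=1,\qquad b_j=e_j/\kappa_j,\qquad e_{j+1}=e_j-Ab_j .$$
Then $A(b_0+\dots+b_{n-1})=1-e_n$. If $b_j=\Delta^jc_j$, then
$$e_{j+1}=\Delta^j\int_0^1w_s^{j-1}\,(c_j-c_j\circ f_s)\,ds .$$
By Taylor's formula and induction, $b_j=\Delta^jc_j$ with $c_j\in C^{r-1-j}$ for $j\le r-1$. For finite $r$, uniform continuity of $c_{r-1}$ gives $e_r=o(|\Delta|^{r-1})$. Let $\chi$ be a smooth bump function equal to $1$ near $0$.

*Finite $r$.* Take $a=c_0+\chi(\Delta/\varepsilon)(b_1+\dots+b_{r-1})$, which is positive for small $\varepsilon$. Then $E_f=-e_r$ where $\Delta$ is small. It remains to see that $Y$ is $C^r$. Consider
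$$\mathcal A=\{b\in C^{r-1}:\Delta b\in C^r\}=\{b\in C^{r-1}:\Delta\,Db\in C^{r-1}\}.$$
The second description shows that $\mathcal A$ is a Banach algebra containing the inverses of its positive elements. The first shows that it contains $C^r$ and $w_s$. It is stable under $b\mapsto b\circ f_s$, since
$$\Delta\,D(b\circ f_s)=\big((\Delta\,Db)\circ f_s\big)\,Df_s/w_s .$$
These elements depend continuously on $s$, so $A\mathcal A\subset\mathcal A$. Therefore $1/a\in\mathcal A$, that is, $Y\in C^r$.

*The case $r=\infty$.* Take $a=c_0+\sum_{j\ge1}\chi(\Delta/\varepsilon_j)\Delta^jc_j$, with $\varepsilon_j$ so small that
$$\|\chi(\Delta/\varepsilon_j)\Delta^{j-n}c_j\|_{j-n-1}\le2^{-j-1}\inf c_0\qquad(0\le n<j).$$
Then $a$ is smooth and positive, and $a-(b_0+\dots+b_{n-1})\in\Delta^nC^\infty$. The operator $A$ preserves $\Delta^nC^\infty$, which proves the claim. In a bounded family the same $\varepsilon_j$ serve for all members. ∎

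We will also use the following identity. Let $f,g$ commute and preserve a nonatomic measure $dH$. For any continuous function $u$, a change of variables gives
$$\int_x^{f(x)}(u\circ g-u)\,dH=\int_x^{g(x)}(u\circ f-u)\,dH. \tag{2.1}$$

## 3. Actions with a fixed point: proof of Theorem 2

On the circle, use the lifts that fix $K$; all constructions below commute with $T$. Put $k=r$ if $r$ is finite. If $r=\infty$, let $k\ge2$ be arbitrary; no construction depends on $k$. Put $\delta=\max_i|f_i-\mathrm{id}|$, so that $\delta\le C\operatorname{dist}(\cdot,K)$. Fix the vector fields given by Lemma 2.2 for the $2d$ maps $f_i^{\pm1}$.

Let $J$ be a component of the complement of $K$. By Kopell's lemma [Ko], each element of the group is either the identity on $J$ or has no fixed point in $J$. So one of the maps $f_i^{\pm1}$, call it $f=\mathrm{id}+\Delta$, satisfies $f^{-1}\le f_i\le f$ on $J$ for all $i$. Let $Y=\Delta/a$ be its field. Then $Y\asymp\delta$ on $J$. There are only $2d$ possible fields $Y$, so **all estimates below are uniform in $J$**.

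Use the *time coordinate* $t=\int dx/Y$, which identifies $J$ with $\mathbb R$. Let $W(t)=Y(x(t))$. Since $\partial_t=YD$ and $\partial_t\log W=DY$, we have $|\partial_t^jW|\le CW$ for $j\le k$. In particular, a bounded change of $t$ changes $\delta$ by a bounded factor.

Write $\psi=o_k(\delta^m)$ if $|\partial_t^j\psi|\le\omega(\delta)\delta^m$ for $0\le j\le k$, where $\omega$ is bounded, independent of $J$, and tends to $0$ at $0$. One may equivalently use $\delta^jD^j$ in place of $\partial_t^j$. Thus a function that is $o_k(\delta^k)$ extends by zero to a $C^k$ function with zero $k$-jet on $K$.

Suppose $g(x)=\phi_Y^{\tau+e(x)}(x)$, with $|\tau|\le1$ and $e$ bounded. Then
$$g-\phi_Y^\tau=e\int_0^1W(t+\tau+ve)\,dv,\qquad e=(g-\phi_Y^\tau)\int_0^1\frac{dv}{Y(\phi_Y^\tau+v(g-\phi_Y^\tau))}.$$
Since $Y$ is $C^k$, these formulas give $|g-\phi^\tau_Y|\asymp\delta|e|$ and
$$e=o_k(\delta^{k-1})\iff g-\phi_Y^\tau=o_k(\delta^k). \tag{3.1}$$

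**Step 1: an exact linearization.** This is Szekeres' construction [Sz], with uniform bounds. Lemma 2.2 gives $f-\phi_Y^1=o(\delta^k)$. By Lemma 2.1 and (3.1), $E_f=o_k(\delta^{k-1})$.

In the time coordinate, $f(t)=t+1+E_f(t)$ and $\partial_tf\asymp1$. So $\log\partial_tf$ and its first $k-1$ derivatives are $O(\delta)$. Moreover $\sum_{n\in\mathbb Z}\delta\circ f^n\le C|J|\le C$. By the chain rule and induction on the order, the functions $\log\partial_tf^n$, $n\in\mathbb Z$, are uniformly bounded in $C^{k-1}$. Hence
$$H=\lim_{n\to\infty}(f^{-n}+n)=t+u,\qquad u=-\sum_{n\ge1}E_f\circ f^{-n},$$
is a $C^k$ diffeomorphism with $\|u\|_k\le C$, $\partial_tH\asymp1$ and $H\circ f=H+1$. Also $\partial_tH\to1$ at the left end of $J$.

Since $\Delta\circ f_i=f_i\circ f-f_i$ in the coordinate $x$, the derivative of $f_i$ in the time coordinate,
$$\partial_tf_i=\frac{a\circ f_i}{a}\cdot\frac{\Delta\,Df_i}{\Delta\circ f_i},$$
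also tends to $1$ at the left end. The derivative of $Hf_iH^{-1}$ is periodic, so it equals $1$. Thus $H\circ f_i=H+\tau_i$, with $|\tau_i|\le1$.

**Step 2: all generators are close to the flow of $Y$.** In the time coordinate, write $f_i=t+\tau_i+E_i$. Then $E_i=u-u\circ f_i$ and $E_f=u-u\circ f$. By (2.1), each interval $[x,f(x)]$ contains a point where $E_i=o(\delta^{k-1})$. At that point $f_i-\phi_Y^{\tau_i}=o(\delta^k)$ in the coordinate $x$.

The functions $f_i-\phi_Y^\tau$, $|\tau|\le1$, form a compact subset of $C^k(V)$. Lemma 2.1 and (3.1) therefore give
$$f_i-\phi_Y^{\tau_i}=o_k(\delta^k),\qquad E_i=o_k(\delta^{k-1}). \tag{3.2}$$

**Step 3: the path.** In the time coordinate, put $h_s=(1-s)\,\mathrm{id}+sH$. Then
$$f_{i,s}:=h_sf_ih_s^{-1}=t+\tau_i+(1-s)\,E_i\circ h_s^{-1}.$$
The maps $h_s^{-1}$ have bounded displacement and bounded derivatives up to order $k$, so the last term is $o_k(\delta^{k-1})$. By (3.1) and (3.2), in the coordinate $x$,
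$$f_{i,s}-f_i=o_k(\delta^k)\quad\text{uniformly in }s .$$

Do this on every $J$, and put $h_s=\mathrm{id}$ on $K$. The maps $f_{i,s}$ are commuting $C^k$ diffeomorphisms with the same $k$-jets on $K$ as the $f_i$. They depend continuously on $s$ on compact subsets of $V\setminus K$, and the last estimate gives continuity on all of $V$.

**Step 4: the endpoint.** Put $Y_i=\tau_iY$ on each $J$, and $Y_i=0$ on $K$. The flows of the $Y_i$ commute, and $f_{i,1}=\phi_{Y_i}^1$.

To prove that $Y_i$ is $C^r$, let $Z_i$ be the $C^r$ field of Lemma 2.2 for $f_i$. It suffices to show that $Z_i-Y_i=o_k(\delta^k)$. If $\tau_i=0$, both fields vanish on $J$. Otherwise
$$\int_x^{f_i(x)}\frac{dy}{Z_i}=1+o(\delta^{k-1}),\qquad\int_x^{f_i(x)}\frac{dy}{Y}=\tau_i+o(\delta^{k-1}),$$
and the first integral is bounded away from $0$. By Cauchy's mean value theorem, $Z_i-\tau_iY=o(\delta^k)$ at some point between $x$ and $f_i(x)$. Lemma 2.1 concludes the proof. ∎

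The path $(\phi_{Y_i}^s)_i$ joins this endpoint to the trivial action and fixes $K$. **This proves Theorem 1(a).**

## 4. Reduction for the circle

Lift the action to an action of $\Gamma=\mathbb Z^d\times\langle T\rangle$ on $\mathbb R$. The translation number $\tau:\Gamma\to\mathbb R$ is a homomorphism.

We may allow the action of $T$ to vary. Let $T_s>\mathrm{id}$ be a path of $C^r$ diffeomorphisms of $\mathbb R$ with $T_0=T$. Choose a smooth compactly supported $\chi\ge0$, positive on $[0,\max_sT_s(0)]$, with $\sum_n\chi(x+n)=1$. Then
$$k_s(x)=\int_0^x\sum_{n\in\mathbb Z}(\chi\circ T_s^n)\,DT_s^n$$
is a path of $C^r$ diffeomorphisms with $k_0=\mathrm{id}$ and $k_sT_sk_s^{-1}=T$.

It therefore suffices to deform the action of $\Gamma$, keeping $T>\mathrm{id}$, to an action that is $C^r$ conjugate to translations. The resulting circle action is $C^r$ conjugate to rotations, so it can be joined to the trivial one.

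*Suppose $\tau(\Gamma)$ is cyclic.* Write $\Gamma=\ker\tau\times\langle c\rangle$ with $\tau(c)>0$. The group $\ker\tau$ acts on the circle $\mathbb R/\langle c\rangle$ and fixes the support of an invariant measure. By Section 3 it can be deformed to the trivial action while keeping a common fixed point. Along this deformation $T$ remains above the identity.

*Suppose $\tau(\Gamma)$ is not cyclic.* Denjoy's theorem gives an increasing homeomorphism $H$ with
$$H\circ g=H+\tau(g)\qquad(g\in\Gamma).$$
Thus $\ker\tau$ acts trivially. Choose a basis $c,c_1,\dots,c_e$ of $\Gamma/\ker\tau$ such that $T$ is a positive power of $c$. It suffices to deform $(c_1,\dots,c_e)$ to rotations on $\mathbb R/\langle c\rangle$. This is immediate if $e=1$. If $e\ge2$, it follows from Theorem 3 for $r=\infty$ and from Theorem 4 for $r=2$.

**Hence Theorem 1(b) follows from Theorems 3 and 4.**

From now on $H$ is the Denjoy conjugacy, and the *$H$-length* of an interval $I$ is $|H(I)|$. The *distortion* of $g$ on $I$ is $\operatorname{osc}_I\log Dg$. If $g$ is a word in the generators, its distortion on $I$ is at most a constant times the total length of the images of $I$ under the partial products.

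## 5. Smooth actions on the circle: proof of Theorem 3

Identify $\Gamma$ with its image under $\rho$. Let $|g|$ be the word length in the generators $f_i^{\pm1},T^{\pm1}$. We use three known facts.

**(F1)** (Fayad–Khanin [FK].) If $\max_i\operatorname{dist}(q\alpha_i,\mathbb Z)\ge cq^{-C}$ for all $q\ge1$, then $\rho$ is smoothly conjugate to rotations. We may therefore assume that this condition fails for all $c,C$.

**(F2)** (Watanabe [Wa].) A $C^2$ circle diffeomorphism $f$ without periodic points satisfies $\|Df^{\pm n}\|_0=O(n^2)$. By the chain rule, each $\|Dg\|_k$, $g\in\Gamma$, is bounded by a polynomial in $|g|$.

**(F3)** (Denjoy.) Let $p/q$ be a convergent of $\alpha_i$, let $q^+$ be the next denominator, and let $b=|q\alpha_i-p|<1/q^+$. Suppose $I$ has $H$-length between $2b$ and $10b$. Then the intervals $f_i^jI$, $0\le j<q^+$, cover the circle with bounded multiplicity. Hence these $f_i^j$ have bounded distortion on $I$.

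We also use three elementary remarks.

- For each $b$, some interval of $H$-length $b$ has length at most $b$. This follows by averaging.
- A function $\Delta\ge0$ on $\mathbb R$ satisfies Glaeser's inequality $|D\Delta|^2\le2\|D^2\Delta\|_0\,\Delta$.
- Numbers in $[-b,b]$ with sum $S$ can be ordered so that all partial sums have modulus at most $\max(b,|S|)$.

### 5.1 Good elements

For $\gamma\in\Gamma$ with $\tau(\gamma)>0$, put
$$\Delta=\gamma-\mathrm{id}>0,\qquad\eta=\max\Delta,\qquad\beta=\tau(\gamma)\le\eta,\qquad\lambda=\eta^{3/4}.$$
Call $\gamma$ **good** if it is a product of $L$ generators whose partial products have derivative at most $\Lambda$, where
$$L^{1/2}\Lambda\le\lambda^{-1}.$$
Since $\Lambda\ge1$, a good element has $|\gamma|\le\eta^{-3/2}$. So only finitely many good elements have $\eta$ above a given positive number.

**Lemma 5.1.** *Good elements satisfy $|D^k\log D\gamma|\le C_k\lambda^{-k}$ for all $k\ge0$.*

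*Proof.* This is Yoccoz's Schwarzian argument [Yo84]. Let $g_j=s_j\cdots s_1$ be the partial products, $N_j=D\log Dg_j$, and $R=L^{1/2}\Lambda$. The Schwarzian derivative satisfies
$$Sg_j=DN_j-\tfrac12N_j^2=\sum_{l<j}(Ss_{l+1}\circ g_l)(Dg_l)^2=O(R^2).$$
Evaluating at a maximum of $|N_j|$ gives $N_j=O(R)$.

Suppose $D^mN_l=O(R^{m+1})$ for all $l$ and all $m\le k$. Differentiating the sum gives $D^kSg_j=O(R^{k+2})$, hence $D^{k+1}N_j=O(R^{k+2})$. This proves the lemma for $k\ge1$. The case $k=0$ follows because $D\gamma$ takes a value in $[\frac12,\frac32]$ on each interval of length $2\lambda$. ∎

**Lemma 5.2.** *There are good elements with $\eta$ arbitrarily small.*

*Proof.* Since the condition in (F1) fails, there is a sequence of tuples of convergents $p_i/q_i$ with
$$b:=\max_i|q_i\alpha_i-p_i|\to0,\qquad q_i=b^{-o(1)}.$$
Write $\Omega$ for any factor $b^{-o(1)}$. Put $F_i=(f_i^{q_i}T^{-p_i})^{\pm1}$ with $\tau(F_i)>0$, and relabel so that $\tau(F_1)=b$. By (F2), $\|DF_i^{\pm1}\|_1\le\Omega$.

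Let $M=\lfloor b^{-1/2}\rfloor$. Dirichlet's theorem and rational independence give $\gamma=(F_2^mF_1^{-n})^{\pm1}$ with $0\le n\le m\le M$ and $0<\tau(\gamma)\le b/M$. Order its factors $F_i^{\pm1}$ so that all partial products $g$ have $|\tau(g)|\le b$.

Choose $I$ of $H$-length $10b$ with $|I|\le10b$, and let $I_0$ be its middle part of $H$-length $4b$. On $I\cap F_1^{-1}I$, Glaeser's inequality gives $|DF_1-1|\le\Omega b^{1/2}$. Since $I$ consists of ten fundamental intervals of $F_1$, we have there
$$F_1-\mathrm{id}=\tfrac1{10}|I|\,\big(1+O(\Omega b^{1/2})\big).$$
Each partial product $g$ has distortion at most $M\Omega|I|\le\Omega b^{1/2}$ on $I_0$, and maps $[x,F_1x]$ onto $[gx,F_1gx]$. Hence $Dg=1+O(\Omega b^{1/2})$ on $I_0$. As $I_0$ contains $M$ consecutive fundamental intervals of $\gamma$, it follows that $\gamma-\mathrm{id}\le\Omega b^{1/2}|I|$ on $I_0$.

Transport these estimates by the iterates of $f_1$, using (F3) and commutativity. We get $Dg\le C$ everywhere and $\eta\le\Omega b^{1/2}$. Expanding the $F_i$ in generators gives $L\le\Omega b^{-1/2}$ and $\Lambda\le\Omega$. Thus $L^{1/2}\Lambda\le\Omega b^{-1/4}\le\eta^{-3/4}$ eventually. ∎

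### 5.2 The linearizable action attached to a good element

In the rest of Section 5, all objects depend on a good element $\gamma$, and all estimates are uniform as $\eta\to0$. We write $O(\varepsilon^\infty)$ for "$O(\varepsilon^N)$ for every $N$". A quantity is *$\varepsilon$-moderate* if it is $O(\varepsilon^{-C})$ for some $C$. A function is *$\varepsilon$-negligible* if each of its $C^k$ norms is $O(\varepsilon^\infty)$.

By Lemma 5.1, good elements form a bounded family in the coordinate $z=x/\lambda$. Their displacement there is $\Delta/\lambda\le\Delta^{1/4}$. Apply Lemma 2.2 in that coordinate. We obtain $Y=\Delta/a$, where $a\asymp1$ has bounded $z$-derivatives, and $E_\gamma$ and all its derivatives are $O(\Delta^\infty)$. Put
$$t=P(x)=\int_0^x\frac{dy}{Y},\qquad\ell=P(1),\qquad W(t)=Y(x),\qquad E_g=P\circ g-P-\frac{\tau(g)}\beta .$$
We regard functions and maps in either coordinate, $x$ or $t$. All $t$-derivatives of $\log W$ of positive order are bounded.

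Let $\mathcal N$ be the class of periodic functions $E$ such that
$$E=O(\eta^\infty),\qquad\partial_t^kE(t)=O(W(t)^\infty)\quad\text{for all }k\ge1 .$$
Using $x$-derivatives gives the same class.

Call a map $\psi$ *tame* if $(W\circ\psi/W)^{\pm1}$ are $\eta$-moderate. Since $W=O(\eta)$, a tame map satisfies $(W\circ\psi)^{C}=O(W)$ for some $C$. Consequently $\mathcal N$ is stable under composition on the right with tame circle maps whose derivatives are $\eta$-moderate, in either coordinate. It is also stable under sums of $\eta$-moderately many terms.

**Lemma 5.3.**

1. *If $|g|$ is $\eta$-moderate, then $g$ is tame and $E_g\in\mathcal N$.*
2. *A map that moves $t$ by an $\eta$-moderate amount is tame.*
3. *$\beta^C\le\min W\le C\beta$.*

*Proof.* The identity $\Delta\circ g=g\circ\gamma-g$ and (F2) bound $(W\circ g/W)^{\pm1}$ by a polynomial in $|g|$. This gives tameness in (1). Applied to powers of $\gamma$, it gives (2). Applied to $\gamma^j$, $0\le j\le1/\beta$, it gives the lower bound in (3). The upper bound follows from $\min\Delta\le\beta$.

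Let $g$ be a generator. Then $DE_g=(a_g-a)/\Delta$, where
$$a_g=\frac{(a\circ g)\,Dg}{\int_0^1Dg(x+s\Delta)\,ds}$$
has bounded $z$-derivatives. By commutativity,
$$\int_x^{\gamma x}\frac{a_g-a}\Delta=E_\gamma(gx)-E_\gamma(x)=O(\Delta(x)^\infty).$$
So $a_g-a$ is $O(\Delta^\infty)$ at some point of each fundamental interval. By Lemma 2.1 in the coordinate $z$, it is $O(\Delta^\infty)$ everywhere, with all its derivatives. This bounds the derivatives of $E_g$.

Next, (2.1) with $u=P-H/\beta$ gives
$$\int_x^{\gamma x}E_g\,dH=\int_x^{gx}E_\gamma\,dH. \tag{5.1}$$
Split the right side into fundamental intervals of $\gamma$, whose lengths have bounded sum. It is then seen to be $\beta\,O(\eta^\infty)$. Hence $E_g=O(\eta^\infty)$.

For general $g$, use $E_{gh}=E_g\circ h+E_h$ and (F2). ∎

By (3), being $\beta$-negligible means the same in both coordinates, and periodic $\beta$-negligible functions belong to $\mathcal N$. Also $\ell-1/\beta=E_T=O(\eta^\infty)$.

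Define
$$\rho_\gamma(g)=\phi_Y^{\ell\tau(g)}.$$
This action is smoothly conjugate, by $P/\ell$, to the rotations of angles $\alpha_i$.

Call an action $\sigma$ with $\sigma(T)=T$ **admissible** if, in the coordinate $t$,
$$\sigma(f_i)-\mathrm{id}-\ell\alpha_i\in\mathcal N\qquad(1\le i\le d).$$
For a path we require uniformity in the parameter. The actions $\rho$ and $\rho_\gamma$ are admissible. So is any action whose generators are $\beta$-negligibly close to the $f_i$.

If $\sigma$ is admissible, then $\sigma(f_i)(x)=\phi_Y^{e(x)}(f_i(x))$ with $e\in\mathcal N$. For bounded times, the flow of $Y$ has bounded derivatives in the coordinate $z$. Thus $\sigma(f_i)-f_i$ is $\eta$-negligible in the coordinate $x$. Therefore
$$\text{admissible actions converge to }\rho\text{ in }C^\infty\text{ as }\eta\to0. \tag{5.2}$$

### 5.3 Joining consecutive approximations

**Proposition 5.4.** *For every good $\gamma$ with $\eta$ small enough, there are a good $\gamma'$ with $\eta'\le\eta/2$ and an admissible path from $\rho_{\gamma'}$ to $\rho_\gamma$.*

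Primes denote objects attached to $\gamma'$. Admissibility and the coordinate $t$ always refer to $\gamma$.

Theorem 3 follows from this proposition. Start with an element from Lemma 5.2, iterate the proposition, and concatenate the paths. By (5.2), the concatenation converges to $\rho$.

To prove the proposition, we deform $\rho_{\gamma'}$ until its image is virtually cyclic. There remains essentially one generator, which we can deform freely.

*Proof.* **Step 1: elements with small translation number.** Let $p_i/q_i$ be the convergent of $\alpha_i$ with $q_i\le\eta^{-2}<q_i^+$. Put $F_i=f_i^{q_i}T^{-p_i}$, and relabel so that $b=|\tau(F_1)|$ is the largest of the $|\tau(F_i)|$. Then $b<\eta^2$. We claim that
$$b\le C\beta/\eta. \tag{5.3}$$

We may assume $b>\beta$. Choose $I$ of $H$-length $4b$ with $|I|\le4b$. By (F3), some $f_1^j$ with $0\le j<q_1^+$ sends a point $x\in I\cap\gamma^{-1}I$ to a maximum point of $\Delta$. Bounded distortion gives $\Delta(x)\ge c\eta|I|$.

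On the other hand, $I$ contains at least $b/\beta$ consecutive fundamental intervals of $\gamma$, so $\min_I\Delta\le|I|\beta/b$. By Glaeser's inequality, $\sqrt\Delta$ is $C\lambda^{-1/2}$-Lipschitz. Therefore
$$\sqrt{c\eta}\le\sqrt{\beta/b}+C\sqrt{b/\lambda}\le\sqrt{\beta/b}+C\eta^{5/8},$$
which proves (5.3).

**Step 2: long words in the $F_i$.** Work in the coordinate $t$. Let $t_0$ be a minimum point of $W$. For $|t-t_0|\le2\eta^{-2}$, Lemma 5.3 gives $W(t)^C=O(\beta)$. On this interval, $E_\gamma$ and the derivatives of $E_{F_i^{\pm1}}$ are therefore $\beta$-negligible. By (5.1) and (5.3), the functions $E_{F_i^{\pm1}}$ themselves are $\beta$-negligible on $U=[t_0-\eta^{-2},t_0+\eta^{-2}]$.

A diagonal choice gives integers $M=M(\gamma)$ with
$$M^{-1}=O(\beta^\infty),\qquad\|E_{F_i^{\pm1}}\|_{C^k(U)}=O(M^{-4})\quad\text{for every }k.$$
Let $w$ be a product of at most $M^2$ factors $F_i^{\pm1}$ with $|\tau(w)|\le(d+2)b$. We claim that, on the whole $t$-line,
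$$E_w\text{ is }\eta\text{-negligible},\qquad\|E_w\|_k\le C_k\big(|\tau(w)|/\beta+M^{-2}\big). \tag{5.4}$$

Order the factors so that all partial products have $|\tau|\le(d+2)b$. By (5.3), they keep $I=[t_0,t_0+2]$ inside $U$. The chain rule gives $\|E_w\|_{C^k(I)}=O(M^{-2})$.

The intervals $\gamma^jI$, $0\le j\le1/\beta$, cover a period. For these $j$ we have $\sum_{l<j}(W\circ\gamma^l)^N=O(\eta^{N-1})$. By induction on the order of differentiation, $E_{\gamma^j}=\sum_{l<j}E_\gamma\circ\gamma^l$ is $\eta$-negligible. With $v=w-\mathrm{id}=\tau(w)/\beta+E_w$, commutativity gives, on $I$,
$$E_w\circ\gamma^j=E_w+E_{\gamma^j}\circ w-E_{\gamma^j}=E_w+v\int_0^1\partial_tE_{\gamma^j}(t+sv)\,ds .$$
These two expressions prove the two parts of (5.4).

**Step 3: the next good element.** For $i\ge2$, Dirichlet's theorem gives $1\le m_i\le M$ and $|n_i|\le m_i$ such that
$$\gamma_i=F_i^{m_i}F_1^{-n_i}\quad\text{satisfies}\quad0<|\tau(\gamma_i)|\le b/M .$$
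Let $\gamma'$ be the element $\gamma_i^{\pm1}$ with the largest translation number $\beta'$. By (5.3) and (5.4), $\gamma'-\mathrm{id}$ is $\beta$-negligible and $\eta'\le C/M\le\eta/2$.

Order the factors of $\gamma'$ as in Step 2, and expand them in generators. The word has length $L\le CM\eta^{-2}$. Each partial product is a word of length $O(\eta^{-2})$ composed with an element satisfying (5.4). By (F2) and Lemma 5.3(3), its $x$-derivative is $\beta$-moderate. Hence $L^{1/2}\Lambda\le M^{1/2+o(1)}\le\eta'^{-3/4}$, so $\gamma'$ is good.

We record two consequences.

(i) *For $|g|\le M^2$, the difference $\rho_{\gamma'}(g)-g$ is $\beta$-negligible.* Indeed, $|g|$ is $\eta'$-moderate. We have $\rho_{\gamma'}(g)(x)=\phi_{Y'}^{e(x)}(gx)$ with $e=\tau(g)E'_T-E'_g$. By Lemma 5.3 for $\gamma'$ and (F2), the difference is even $\eta'$-negligible in the coordinate $x$.

(ii) *The field $Y'=\Delta'/a'$ is $\beta$-negligible.* The maps $\gamma'$ form a bounded family already in the coordinate $x$. Lemma 2.2 in that coordinate gives a function $\tilde a$ with bounded $x$-derivatives and $\int_x^{\gamma'x}(a'-\tilde a)/\Delta'=O(\Delta'^\infty)$. As in Lemma 5.3, Lemma 2.1 shows that $a'-\tilde a$ is $\eta'$-negligible. So $1/a'$ has bounded $x$-derivatives, which proves (ii).

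**Step 4: making the image virtually cyclic.** Define homomorphisms $\pi:\Gamma\to\mathbb Q$ and $\tau^*:\Gamma\to\mathbb R$ by
$$\pi(T)=0,\qquad\pi(F_1)=1,\qquad\pi(F_i)=n_i/m_i\quad(i\ge2),$$
$$\tau^*(T)=1,\qquad\tau^*(f_i)=p_i/q_i+\pi(f_i)\,\tau(F_1).$$
Then $|\pi(f_i)|\le1/q_i$ and $\tau^*(f_1)=\tau(f_1)$. For $i\ge2$,
$$\tau^*(\gamma_i)=0,\qquad|\tau(f_i)-\tau^*(f_i)|\le\frac{\beta'}{m_iq_i}. \tag{5.5}$$

Consider the actions $g\mapsto\phi_{Y'}^{\ell'((1-s)\tau(g)+s\tau^*(g))}$, $s\in[0,1]$. Since $\ell'\beta'\to1$, their generators differ from those of $\rho_{\gamma'}$ by bounded-time maps of $Y'$. By (i) and (ii), this path is admissible. Call its endpoint $\sigma$.

The group $G$ of circle maps defined by $\sigma$ is isomorphic to $\tau^*(\Gamma)/\mathbb Z$. Since $\tau(F_1)$ is irrational, $\pi$ descends to $G$ and has finite kernel $G_0$ there. Write
$$G=G_0\times\langle c\rangle,\qquad\pi(c)=1/m,\quad m\in\mathbb N .$$
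In the coordinate $t$, put $\epsilon_g=\sigma(g)-\mathrm{id}-\ell\tau^*(g)$. This depends only on the image of $g$ in $G$. By Lemma 5.3, (i), (ii) and (5.5), the functions $\epsilon_{f_i}$ and $\epsilon_{F_1}$ belong to $\mathcal N$. We claim that
$$0\le\pi(g)\le1\ \Longrightarrow\ \sigma(g)\text{ is tame and }\epsilon_g\text{ is }\eta\text{-negligible in }t. \tag{5.6}$$

To see this, represent $g\in G$ by $hw$, where
$$h=\prod f_i^{k_i}\quad(0\le k_i<q_i),\qquad w=\prod F_i^{l_i}\quad(0\le l_i<m_i\text{ for }i\ge2).$$
Then $|\pi(w)|\le d+1$, so $w$ has $O(M)$ factors. By (5.5), $\tau$ and $\tau^*$ differ by at most $d\beta'$ on each of $h$ and $w$. Since $\tau^*(w)=\pi(w)\tau(F_1)$, we get $|\tau(w)|\le(d+2)b$.

By (5.3), (5.4) and Lemma 5.3, the map $hw$ is tame and $E_{hw}$ is $\eta$-negligible in $t$. Finally, $\sigma(hw)=\phi_{Y'}^{O(1)}\circ\rho_{\gamma'}(hw)$ is $\beta$-negligibly close to $hw$, by (i) and (ii). This proves (5.6).

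**Step 5: averaging.** We stay in the coordinate $t$. Let $\Sigma=\{g\in G:0\le\pi(g)<1\}$, a set with $m|G_0|$ elements. Put
$$k_s=\mathrm{id}+s\operatorname*{avg}_{g\in\Sigma}\epsilon_g .$$
By (5.6), these are diffeomorphisms $\eta$-negligibly close to the identity. The identity $\epsilon_{hg}=\epsilon_h\circ\sigma(g)+\epsilon_g$ and commutativity give
$$k_s\sigma(h)k_s^{-1}=\mathrm{id}+\ell\tau^*(h)+\Big((1-s)\epsilon_h+s\operatorname*{avg}_{g\in\Sigma}\epsilon_h\circ\sigma(g)\Big)\circ k_s^{-1}.$$
For $h=f_i$, the last term is in $\mathcal N$ by (5.6). Also $\ell(\tau^*(f_i)-\alpha_i)=O(\beta^\infty)$. So this path is admissible.

At $s=1$ the last term equals $\operatorname{avg}_{g\in\Sigma}(\epsilon_{hg}-\epsilon_g)\circ k_1^{-1}$. It vanishes for $h\in G_0$, so $G_0$ now acts by translations. Since $c\Sigma=(\Sigma\setminus G_0)\cup F_1G_0$, for $h=c$ it equals $e/m$, where
$$e=\operatorname*{avg}_{g\in G_0}\epsilon_{F_1}\circ\sigma(g)\circ k_1^{-1}\in\mathcal N .$$

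**Step 6: removing the last error.** The function $e$ is invariant under the translations by which $G_0$ acts. We therefore get a path of actions by keeping $G_0$ fixed and letting $c$ act by
$$c_s=\mathrm{id}+\ell\tau^*(c)+se/m,$$
with $s$ decreasing from $1$ to $0$. For $0\le j\le m$,
$$c_s^j-\mathrm{id}-j\ell\tau^*(c)=\frac sm\sum_{l<j}e\circ c_s^l .$$
By the chain rule, this function is $\eta$-negligible. So $c_s^j$ is uniformly close to $\sigma(c^j)$, and it is tame by (5.6). The displayed function therefore belongs to $\mathcal N$. The same follows for the inverses of the $c_s^j$.

Each $f_i$ has image in $c^jG_0$ for some $|j|\le m$, so this path is admissible. It ends at the translations by $\ell\tau^*(g)$. Moving $\tau^*$ linearly to $\tau$ gives a last admissible path, which ends at $\rho_\gamma$. ∎

## 6. $C^2$ actions on the circle: proof of Theorem 4

This section is independent of Section 5. Write $\alpha_i=\tau(f_i)$. A *metric* is a form $m=e^v dx$ on $\mathbb T$ with $v\in C^1$. Put
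$$\theta_i^m=d\log(f_i^*m/m),\qquad\varepsilon(m)=\Big(\int m\Big)\max_i\sup\frac{|\theta_i^m|}{m}.$$
If $h$ is the normalized arclength coordinate of $m$, then $\varepsilon(m)=\max_i\|D\log D(hf_ih^{-1})\|_0$. So we need a path of metrics along which $\varepsilon\to0$.

The form $\theta_i^m$ is affine in $v$. Hence, if $m\asymp\tilde m$, then
$$\varepsilon(m^{1-s}\tilde m^s)\le C\max(\varepsilon(m),\varepsilon(\tilde m))\qquad(0\le s\le1).$$
This is the interpolation used in [Na14, EN23]. It therefore suffices to find a *sequence* of metrics with $\varepsilon\to0$ whose consecutive terms are uniformly comparable.

We use Navas' theorem [Na23] (see also [EN21, §§2.1, 5.2]): under the hypothesis of Theorem 4, there are metrics $m$ for which $\max_i\int|\theta_i^m|$ is arbitrarily small.

### 6.1 Boxes

**Lemma 6.1.** *There are integers $Q_n$ with $Q_{n+1}\ge2Q_n$, and boxes*
$$S_n=\{f_1^{a_1}\cdots f_d^{a_d}:0\le a_i<r_{i,n}\},\qquad\prod_ir_{i,n}=Q_n,$$
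*counted with multiplicity, such that:*

- *each $\alpha_i$ is within $2/Q_{n+1}$ of $\frac1{Q_n}\mathbb Z$;*
- *$S_n$ can be listed as $(g_j)_{0\le j<Q_n}$, with $\tau(g_j)$ within $2d/Q_{n+1}$ of $j/Q_n$ modulo $1$.*

*Proof.* Let $Q'\ge2$ be any integer, and put $N=Q'/2$ and $R_0=1$. Dirichlet's theorem, applied successively to $R_{i-1}\alpha_i$, gives coprime $p_i,r_i$ with
$$R_i:=r_iR_{i-1}\le N,\qquad|\alpha_i-p_i/R_i|\le\frac1{Nr_i}.$$
Put $Q=R_d$. The sums $\sum a_ip_i/R_i$ with $0\le a_i<r_i$ run once through $\frac1Q\mathbb Z/\mathbb Z$. So $(Q,Q')$ has the properties required of $(Q_n,Q_{n+1})$.

Thus every $Q'\ge2$ has a predecessor $Q\le Q'/2$. Every $Q$ has only finitely many successors, because some $\alpha_i$ is irrational. König's lemma gives an infinite chain. ∎

Put $L_0=2d+2$. An *$n$-interval* is an interval whose $H$-length is at least $L_0/Q_n$ and at most a fixed multiple of this. Constants below never depend on $n$.

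The images of an $n$-interval $I$ under $S_n$ cover the circle with bounded multiplicity. The partial products of an element of $S_n$ lie in $S_n$, so elements of $S_n$ have bounded distortion on $I$. It follows that
$$A_n:=\frac1{Q_n}\sum_{g\in S_n}g^*dx\asymp\frac{dx}{Q_n|I|}\quad\text{on }I. \tag{6.1}$$
In particular, $n$-intervals at $H$-distance $O(1/Q_n)$ have comparable lengths, and $g^*A_n\asymp A_n$ for $g\in S_n$.

**Lemma 6.2.** *There are metrics $m_n\asymp A_n$ of mass one with $\varepsilon(m_n)\to0$.*

*Proof.* Fix $m=e^vdx$, and let $m_n$ be $\prod_{g\in S_n}(g^*m)^{1/Q_n}$, normalized to mass one. The average of $v\circ g$ over $S_n$ converges uniformly to $\int v\,dH$. On an interval $I$ of $H$-length $L_0/Q_n$,
$$\prod_{g\in S_n}(Dg)^{1/Q_n}\asymp|I|^{-1}\prod_{g\in S_n}|gI|^{1/Q_n}.$$
The last product is independent of $I$ up to a bounded factor. Indeed, for two choices of $I$, the images can be matched at $H$-distance $O(1/Q_n)$. Hence $m_n\asymp A_n$, with constants independent of $m$ once $n$ is large.

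By commutativity, $\theta_i^{m_n}$ is the average of the forms $g^*\theta_i^m$. Write $|\theta_i^m|=\varphi\,dx$. At $x\in I$,
$$\frac{|\theta_i^{m_n}|}{m_n}\le C\sum_{g\in S_n}\varphi(gx)|gI|\le C\int\varphi\,dx+o(1),$$
uniformly as $n\to\infty$. Navas' theorem and a diagonal choice of $m$ finish the proof. ∎

It remains to interpolate between $m_n$ and $m_{n+1}$, whose ratio need not be uniformly bounded.

### 6.2 A property of the Poisson kernel

Let $\Pi_s(y)=s/(\pi(s^2+y^2))$ for $s>0$.

**Lemma 6.3.** *If $v\in C^2(\mathbb R)$ is periodic and $|v''|\le e^v$, then $U=e^v*\Pi_s$ satisfies $|(\log U)''|\le CU$, with $C$ absolute.*

*Proof.* From any point, integrate $|v'v''|\le|v'|e^v$ in the direction in which $v$ decreases, up to the first critical point. This gives $v'^2\le2e^v$. So $\varrho=e^{-v/2}$ is $1$-Lipschitz, and $|(e^v)^{(j)}|\le C\varrho^{-j}e^v$ for $j=1,2$.

Fix $y$ and put $R=\max(s,\varrho(y))$. Since $\varrho\le2R$ on $[y-s,y+s]$, we have $U(y)\ge1/(8R^2)$. It suffices to prove that $|U^{(j)}(y)|\le CR^{-j}U(y)$ for $j=1,2$.

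If $R=s$, use $|\Pi_s^{(j)}|\le Cs^{-j}\Pi_s$.

If $R=\varrho(y)$, split $e^v$ using a cutoff at scale $R$ that equals $1$ within $R/4$ of $y$ and is supported within $R/2$ of $y$. In the near part, differentiate the function. In the far part, differentiate the kernel and use $|\Pi_s^{(j)}(\xi)|\le C|\xi|^{-j}\Pi_s(\xi)$. ∎

### 6.3 From $m_n$ to $m_{n+1}$

Fix a large $n$. Put $Q=Q_n$, $\sigma=1/Q_{n+1}$ and $\varepsilon=\varepsilon(m_n)+1/n$. From now on, $x$ is the coordinate in which $m_n=dx$. Then $|D\log Df_i|\le\varepsilon$, and $Dg\asymp1$ for $g\in S_n$.

By (6.1), this change of coordinate has bounded distortion on $(n+1)$-intervals $I$. So we still have $m_{n+1}\asymp\sigma\,dx/|I|$ on $I$. The proof of (6.1) also applies in the new coordinate, and gives
$$|D\log Dg|\le\varepsilon\sum_{h\in S_{n+1}}Dh\le C/|I|\quad\text{on }I,\qquad g\in S_{n+1}. \tag{6.2}$$

**Step 1: smoothing $H$ at scale $\sigma$.** Choose a lift $F$ of an element of $S_{n+1}$ with $3L_0\sigma\le\tau(F)\le5L_0\sigma$. Put $\delta=F-\mathrm{id}$. Then $\delta\asymp|I|$ on $(n+1)$-intervals $I$. Moreover $DF\asymp1$ and $|D^2F|\le C/\delta$.

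Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $\chi'<0$ on $(0,1)$. Define
$$y(x)=H(x)+\int_x^{F(x)}\chi(w)\,dH(\xi),\qquad w=\frac{\xi-x}{F(x)-x}.$$
For fixed $x_*<x$, this equals $H(x_*)+\int_{x_*}^\infty\chi(w)\,dH(\xi)$. So $y$ is $C^2$, and
$$Dy=\int_x^{F(x)}|\chi'(w)|\,\frac{1-w+wDF(x)}{\delta(x)}\,dH(\xi).$$
Cut $[x,F(x)]$ into three parts of equal $H$-length. The outer parts are $(n+1)$-intervals, so $w$ stays away from $0$ and $1$ on the middle part. Therefore
$$y=H+O(\sigma),\qquad Dy\asymp\sigma/\delta,\qquad|D^2y|\le C\sigma/\delta^2 .$$

Put $E_i=y\circ f_i-y-\alpha_i$. By commutativity and invariance of $dH$,
$$E_i(x)=\int_x^{F(x)}\big(\chi(\tilde w)-\chi(w)\big)\,dH(\xi),\qquad\tilde w=\frac{f_i(\xi)-f_i(x)}{f_i(F(x))-f_i(x)}.$$
Rescale a neighbourhood of $[x,F(x)]$ to unit size. Then $F$ is bounded in $C^2$. After composition on the left with an affine map, which does not change $\tilde w$, the map $f_i$ is $O(\varepsilon\delta)$-close to the identity in $C^2$. Hence $|D^jE_i|\le C\varepsilon\sigma\delta^{1-j}$ for $j=0,1,2$.

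Now use $y$ as the coordinate, with primes for $y$-derivatives. Write $m_n=\mu\,dy=e^u dy$. Then $\mu\asymp\delta/\sigma$ and $m_{n+1}\asymp dy$. We have
$$|u'|\le C/\sigma,\qquad f_i=y+\alpha_i+E_i,\qquad|E_i^{(j)}|\le C\varepsilon\sigma^{2-j}\mu\quad(j=0,1,2). \tag{6.3}$$

Every $g\in\Gamma$ equals $y+\tau(g)+O(\sigma)$. For $g\in S_{n+1}$, (6.2) gives $g'\asymp1$ and $|g''|\le C/\sigma$. For $g\in S_n$ we have $\delta\circ g\asymp\delta$, so Lemma 6.1 gives
$$\mu(y+j/Q)\asymp\mu(y)\qquad(j\in\mathbb Z). \tag{6.4}$$

**Step 2: a periodic model for $\mu$.** The inequality $|D\log Df_i|\le\varepsilon$ reads $|(u\circ f_i-u+\log f_i')'|\le\varepsilon\mu$. Together with (6.3), it gives
$$|(u\circ f_i-u)'|\le C\varepsilon\mu,\qquad|u\circ f_i-u(\cdot+\alpha_i)|\le C\varepsilon\sigma\mu .$$
Convolve $u$ with a smooth probability kernel of width $\sigma$, and average over the translations by $\frac1Q\mathbb Z$. By (6.4), the resulting $\frac1Q$-periodic function $u_1$ satisfies $u_1=u+O(1)$ and
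$$|u_1'(\cdot+\alpha_i)-u_1'|\le C\varepsilon\mu .$$

Let $b=\max_i\operatorname{dist}(\alpha_i,\frac1Q\mathbb Z)\in(0,2\sigma]$, and put $v_0(y)=b^{-1}\int_y^{y+b}u_1$. Then $v_0=u+O(1)$ and $bv_0''=u_1'(\cdot+b)-u_1'$. Define $\mu_s=e^{v_s}=e^{v_0}*\Pi_s$ for $s>0$, and $\mu_0=e^{v_0}$. For all $s\ge0$, the function $v_s$ is $\frac1Q$-periodic and
$$|v_s'|\le C/\sigma,\qquad|v_s''|\le C/\sigma^2,\qquad b\,|v_s''|\le C\varepsilon\mu_s. \tag{6.5}$$

For $s=0$ these bounds follow from the construction. The first two persist because they are equivalent to $|\mu_s^{(j)}|\le C\sigma^{-j}\mu_s$ for $j=1,2$. The third persists by Lemma 6.3, applied to $v_0+\log(C\varepsilon/b)$.

**Step 3: spreading the errors.** List $S_{n+1}$ as $(g_l)$ according to Lemma 6.1. Let $p_l$ be the mass that $\Pi_s$ gives to $[(l-\frac12)\sigma,(l+\frac12)\sigma]+\mathbb Z$. Put
$$y_s=\sum_lp_l\,(g_l-\tau(g_l)).$$
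Then $y_s=y+O(\sigma)$, $y_s'\asymp1$ and $|y_s''|\le C/\sigma$. By commutativity,
$$y_s\circ f_i=y_s+\alpha_i+E_{i,s},\qquad E_{i,s}=\sum_lp_l\,E_i\circ g_l .$$
Since $\sum_lp_l\,\mu\circ g_l\asymp\mu_s$, (6.3) gives $|E_{i,s}^{(j)}|\le C\varepsilon\sigma^{2-j}\mu_s$ for $j\le2$. The same bounds hold in the coordinate $y_s$. In particular $|E_{i,s}'|\le C\varepsilon$, because $\sigma\mu_s\le C$.

Consider the metric $m^s=\mu_s(y_s)\,dy_s$, whose mass is $\asymp1$. In the coordinate $y_s$,
$$\log(f_i^*m^s/m^s)=v_s(\cdot+\alpha_i+E_{i,s})-v_s+\log(1+E_{i,s}').$$
By (6.5) and the periodicity of $v_s$, the derivative of this function has modulus at most
$$|v_s'(\cdot+\alpha_i)-v_s'|+C\big(\sigma^{-2}|E_{i,s}|+\sigma^{-1}|E_{i,s}'|+|E_{i,s}''|\big)\le C\varepsilon\mu_s .$$
Thus $\varepsilon(m^s)\le C\varepsilon$.

Finally, $m^s\asymp\mu_s(y)\,dy$. We have $\mu_s\asymp\mu$ for sufficiently small $s$, and $\mu_{2s}\asymp\mu_s$ for all $s$, and $\mu_1\asymp1$. For $k$ large, the consecutive terms of
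$$m_n,\ m^{2^{-k}},\ m^{2^{-k+1}},\ \dots,\ m^1,\ m_{n+1}$$
are therefore comparable, with constants independent of $n$. Concatenating these finite sequences over all large $n$ gives the required sequence of metrics. This proves Theorem 4 and completes the proof of Theorem 1. ∎

## References

- **[Be]** M. Benhenda, *Circle diffeomorphisms: quasi-reducibility and commuting diffeomorphisms*, Nonlinearity 25 (2012).
- **[BE]** C. Bonatti, H. Eynard-Bontemps, *Connectedness of the space of smooth actions of $\mathbb Z^n$ on the interval*, Ergodic Theory Dynam. Systems 36 (2016); arXiv:1209.1601.
- **[Ey]** H. Eynard-Bontemps, *On the connectedness of the space of codimension one foliations on a closed 3-manifold*, Invent. Math. 204 (2016); arXiv:1404.5884.
- **[EN21]** H. Eynard-Bontemps, A. Navas, *(Arc-)connectedness for the space of $\mathbb Z^d$ actions by $C^2$ diffeomorphisms on 1-manifolds*, arXiv:2103.06940.
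- **[EN23]** H. Eynard-Bontemps, A. Navas, *The space of $C^{1+ac}$ actions of $\mathbb Z^d$ on a one-dimensional manifold is path-connected* (with an appendix with T. Virot), arXiv:2306.17731.
- **[EN26]** H. Eynard-Bontemps, A. Navas, *How (not) to prove (un)distortion for diffeomorphisms of one-manifolds*, arXiv:2607.04001.
- **[FK]** B. Fayad, K. Khanin, *Smooth linearization of commuting circle diffeomorphisms*, Ann. of Math. 170 (2009); arXiv:math/0605214.
- **[Ko]** N. Kopell, *Commuting diffeomorphisms*, in Global Analysis, Proc. Sympos. Pure Math. 14 (1970).
- **[Na14]** A. Navas, *Sur les rapprochements par conjugaison en dimension 1 et classe $C^1$*, Compos. Math. 150 (2014).
- **[Na23]** A. Navas, *On conjugates and the asymptotic distortion of one-dimensional $C^{1+bv}$ diffeomorphisms*, Int. Math. Res. Not. (2023).
- **[Sz]** G. Szekeres, *Regular iteration of real and complex functions*, Acta Math. 100 (1958).
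- **[Wa]** N. Watanabe, *Growth sequences for circle diffeomorphisms*, Geom. Funct. Anal. 17 (2007); arXiv:math/0602447.
- **[Yo84]** J.-C. Yoccoz, *Conjugaison différentiable des difféomorphismes du cercle dont le nombre de rotation vérifie une condition diophantienne*, Ann. Sci. École Norm. Sup. 17 (1984).
- **[Yo95]** J.-C. Yoccoz, *Centralisateurs et conjugaison différentiable des difféomorphismes du cercle*, Astérisque 231 (1995).
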